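\documentclass[letterpaper,12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[authoryear,comma,square]{natbib}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\SoS}{\textnormal{SoS}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Confidence Intervals for Adaptively Selected Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Investigators often decide which parameter to examine next by looking at
the intervals they already have. Earlier methods that cover $k$ linear
combinations of normal means chosen in this way need intervals whose
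length grows as a power of $k$ or of the dimension, and $k^{1/4}$ standard
errors is the best that adding noise can achieve. I show that a power of
$\log k$ is enough. For any known covariance matrix, an explicit procedure
controls the probability that any selected parameter is missed, with
intervals longer than Bonferroni intervals for $k$ prespecified parameters
by a factor $O(\log^{3/2}k)$. The length does not depend on the number of
candidate parameters, and the selection rule may be unknown and
adversarial. The construction extends to sub-Gaussian data. It also gives
intervals of length $n^{-1/2}$, up to logarithmic factors, for adaptively
chosen classifiers or treatment policies when the covariate distribution
is known. Recentering is essential: intervals that contain the usual
estimate need length of order $k^{1/4}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Selection seldom happens only once. A screen points to a few treatments,
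their intervals suggest a comparison, and the comparison suggests a
subgroup. By the end of the study the investigator has intervals for $k$
parameters out of an enormous number that might have been examined. Each
was chosen with the help of earlier results from the same data, by a rule
that nobody could write down.

\citet{bhs} proposed controlling the probability that any interval for a
selected parameter fails to cover, the \emph{simultaneous over the
selected} (\SoS) error rate. For the $k$ largest of $m$ independent
estimates, they showed that one endpoint needs adjusting only for the $k$
parameters reported, while the other is adjusted for all $m$. This raises
a general question. Can the price of selection be made to depend on how
many parameters are reported, and not on how many were available?

Most later work treats a single act of selection by a known rule. Examples
are hybrid intervals \citep{akm}, which build on conditional inference
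\citep{lee}, and intervals that adjust only for plausible competitors
\citep{zf24,zf25,shi}. The intervals of \citet{berk} allow an unknown
rule, but pay for every candidate. Splitting the information in the data
\citep{rasines,leiner} allows an unknown rule and pays only for the
parameters reported. However, it can be used just once: its guarantee ends
when an interval influences the next choice.

Repeated selection is the subject of \emph{adaptive data analysis}
\citep{dwork15a,bassily}. There, adding noise to each reported estimate
keeps the error to about $k^{1/4}$ standard errors. \citet{russo} proved
this rate for normal estimates, and \citet{wang} showed that no way of
adding noise improves it. For means of arbitrary bounded functions under a
completely unknown distribution, a polynomial price is unavoidable
\citep{hu,su}. \citet{elder} asked whether the nonadaptive rate can be
recovered if the investigator is assumed to know no more than the
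statistician. To my knowledge, every previous guarantee against arbitrary
selection, even for normal estimates with known covariance, grows as a
power of $k$ or of the dimension.

This paper removes the polynomial price in that model, with no assumption
about the investigator. The data are split into logarithmically many
replicates. The first supplies the estimates, and each of the others
checks the one before it. An investigator can learn about a replicate only
from the corrections it triggers. It turns out that she must use up
several corrections at one level to provoke a single correction at the
next. The last replicate therefore triggers none, and remains as good as
fresh data.

Several ingredients are borrowed. Keeping a working estimate and
correcting it only when a check fails is the idea of private
multiplicative weights \citep{hr}, also used for multicalibration
\citep{hkrr}. Bounding selection effects by counting short records of such
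corrections is due to \citet{dwork15b} and \citet{bh}. The corrections are
perceptron steps. Hierarchies of estimators that correct one another also
occur in adversarially robust streaming \citep{wz,glwyz}. The new element
is the chain of checks between replicates, together with the contraction
\eqref{eq:contract} along it.

\section{Simultaneous over adaptively selected parameters}\label{sec:sos}

Let $Y\sim N(\theta,\Sigma)$, with $\theta\in\R^m$ unknown and
$\Sigma\ne0$ known and possibly singular. A \emph{procedure} holds $Y$. In
round $t$ an \emph{analyst} names a vector $u_t\in\R^m$, and the procedure
reports an interval $\cI_t$ for $u_t^\top\theta$. There are $k$ rounds,
where $k=\infty$ is allowed. An analyst is any sequence of measurable maps
\[
  u_t=g_t(\cI_1,\dots,\cI_{t-1},\xi),
\]
where $\xi$ is independent of the data and of the procedure's random
numbers. The procedure does not know the maps $g_t$. Both they and the law
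of $\xi$ may depend on $\theta$. The error rate is
\[
  \SoS\equiv\Pr\{\exists\,t:\ u_t^\top\theta\notin\cI_t\}.
\]
Controlling it also protects a random number of rounds, and any later
choice among the reported intervals. For $\alpha\in(0,1)$ and an integer
$L\ge1$, write
\begin{equation}\label{eq:lambda}
  \lambda_t\equiv\log(16Lt^2/\alpha).
\end{equation}

\begin{theorem}\label{thm:main}
Let $d=\min(k,\rank\Sigma)$ and $L=\lceil\log_7(d+2)\rceil$. There is an
explicit randomized procedure whose $t$th interval has half-length at most
\[
  8\,(L+1)^{3/2}\sqrt{\lambda_t}\;(u_t^\top\Sigma u_t)^{1/2},
\]
and which has $\SoS\le\alpha$ for every $\theta$ and every analyst.
\end{theorem}

Bonferroni intervals for $k$ parameters fixed in advance have half-length
of order $\sqrt{\log(k/\alpha)}$ standard errors. Arbitrary adaptive
selection thus costs at most a further factor of order $\log^{3/2}(d+2)$.
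For fixed $\alpha$ the half-length is $O(\log^2k)$, whatever the value of
$m$. The proof is in Section~\ref{sec:normal}.

The analyst may also explore most of the data freely. For $0<\gamma<1$ and
an independent $G\sim N(0,\Sigma)$, the vectors
\begin{equation}\label{eq:fission}
  Y'=Y+\sqrt{\gamma/(1-\gamma)}\,G,\qquad
  Y''=Y-\sqrt{(1-\gamma)/\gamma}\,G
\end{equation}
are independent, with covariances $\Sigma/(1-\gamma)$ and $\Sigma/\gamma$.
Give $Y'$ to the analyst as part of $\xi$ and run the procedure on $Y''$.
The lengths are multiplied by $\gamma^{-1/2}$.
Proposition~\ref{prop:raw} shows that something must be withheld.

\section{Controlling \SoS{} by checking each replicate against the next}
\label{sec:general}

The construction uses only a known bound on a moment generating function,
so I give it in that generality. Let $V$ be a real vector space and
$\theta$ an unknown linear functional on $V$. The analyst names
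$u_t\in V$, and the parameter is $\theta(u_t)$. The data are independent
random linear functionals $Y^0,Y^1,\dots,Y^L$. I call $Y^0$ the
\emph{pilot}. Assume that a known, convex, even function
$\Lambda:V\to[0,\infty)$ with $\Lambda(0)=0$ satisfies
\begin{equation}\label{eq:mgf}
  \EE\exp\{Y^j(c)-\theta(c)\}\le\exp\Lambda(c),
  \qquad c\in V,\quad 1\le j\le L.
\end{equation}
All maps are taken to be jointly measurable.

\subsection{The intervals}

Fix step sizes $\eta_t>0$ and a number $D\ge0$. The procedure has $L$
\emph{layers}. Layer $j$ has a \emph{state} $c_j\in V$, initially $0$, and
a \emph{score}
\[
  F_j(c)\equiv Y^j(c)-Y^{j-1}(c)-2\Lambda(c).
\]
A large score means that replicates $j-1$ and $j$ disagree in direction
$c$ by more than chance would explain.

In round $t$, each layer repeats the following step for as long as it
applies: if
\begin{equation}\label{eq:move}
  F_j(c_j+s\eta_tu_t)\ge F_j(c_j)+16\lambda_t
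  \quad\text{for some } s\in\{-1,1\},
\end{equation}
replace $c_j$ by $c_j+s\eta_tu_t$. Call this a \emph{move}. Since $F_j$ is
concave, at most one sign qualifies. To guarantee termination, a layer
that has made $\lfloor D\rfloor+1$ moves in total never moves again.

When the layers have stopped, put
$\Lambda_j^\pm=\Lambda(c_j\pm\eta_tu_t)$ and
\[
  a_j=\frac{\Lambda_j^+-\Lambda_j^-}{\eta_t},\qquad
  h_j=\frac{16\lambda_t+\Lambda_j^++\Lambda_j^--2\Lambda(c_j)}{\eta_t}.
\]
The two inequalities saying that \eqref{eq:move} fails rearrange to
\begin{equation}\label{eq:rest}
  |Y^j(u_t)-Y^{j-1}(u_t)-a_j|<h_j.
\end{equation}
The procedure reports the closed interval
\begin{equation}\label{eq:interval}
  \cI_t\equiv Y^0(u_t)+\sum_{j=1}^La_j\ \pm\
  \Bigl(\sum_{j=1}^Lh_j+\frac{\lambda_t+\Lambda(\eta_tu_t)}{\eta_t}\Bigr).
\end{equation}
The replicates $Y^1,\dots,Y^L$ enter \eqref{eq:interval} only through the
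moves they cause.

\subsection{Coverage}

The pilot need only be roughly right. Define the event
\[
  \cP\equiv\bigl\{\theta(c)-Y^0(c)\le\Lambda(c)+D
  \text{ for all $c$ in the span of } u_1,u_2,\dots\bigr\}.
\]

\begin{prop}\label{prop:cover}
Suppose \eqref{eq:mgf} holds and $7^L>1+D/(2\lambda_1)$. For every analyst
there is an event $\cE$ with $\Pr(\cE)\ge1-\alpha/2$ such that on
$\cE\cap\cP$:
\begin{enumerate}
\item[(i)] $\theta(u_t)\in\cI_t$ for every $t$;
\item[(ii)] if $\Lambda(c/2)\le\Lambda(c)/4$ for all $c$, then
$\sum_j\Lambda(c_j)\le3D+5\lambda_1$ at the end of every round.
\end{enumerate}
\end{prop}

Part (ii) serves only to bound the lengths when $\Lambda$ is not
quadratic. The proof compares the actual run with runs in which the upper
layers ignore the data.

Label a move of layer $i$ in round $t$ with sign $s$ by $(t,i,s)$, and
give it \emph{cost} $\lambda_t$. A \emph{script} $\omega$ is a finite,
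possibly empty, sequence of labels, and $|\omega|$ is its total cost. By
\eqref{eq:lambda}, the sum of $e^{-\lambda_t}$ over all labels is at most
$\alpha\pi^2/48<1/2$. Summing over the length of the script gives
\begin{equation}\label{eq:kraft}
  \sum_\omega e^{-|\omega|}\le2.
\end{equation}

Let $0\le j<L$, and let $\omega$ involve only layers above $j$. In the
\emph{$(j,\omega)$-run}, layers $j+1,\dots,L$ make exactly the moves
listed in $\omega$, regardless of their scores. Layers $1,\dots,j$, the
report \eqref{eq:interval}, and the analyst operate as usual. Write
$c_i^\omega$, $i>j$, for the final states in this run. Two facts follow by
induction on the round.
\begin{enumerate}
\item[(R1)] The $(j,\omega)$-run is determined by
$\cF_j\equiv\sigma(\xi,Y^0,\dots,Y^j)$.
\item[(R2)] If $\omega$ lists the moves actually made by the layers above
$j$ through some round, then the $(j,\omega)$-run agrees with the actual
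run through that round. If it lists all their moves, the runs agree
forever.
\end{enumerate}
Finally, set $H_1(c)=Y^1(c)-\theta(c)-\Lambda(c)$, and $H_i=F_i$ for
$i\ge2$. On $\cP$,
\begin{equation}\label{eq:pilot}
  F_1(c)\le H_1(c)+D\quad\text{for all $c$ in the span of the $u_t$.}
\end{equation}

\begin{lemma}\label{lem:scripts}
Fix $p\in\{1,\dots,L\}$ and $\beta\in\R$, and let $j=\max(p-2,0)$. With
probability at least $1-2e^{-\lambda_1}$, every script $\omega$ for the
layers above $j$ satisfies
\[
  \sum_{i=p}^LH_i(\beta c_i^\omega)\le2|\omega|+2\lambda_1 .
\]
\end{lemma}

\begin{proof}
For fixed $c$, \eqref{eq:mgf} gives $\EE e^{H_1(c)}\le1$. For $i\ge2$,
\[
  H_i(c)=\{Y^i(c)-\theta(c)-\Lambda(c)\}
        +\{Y^{i-1}(-c)-\theta(-c)-\Lambda(-c)\},
\]
so independence and \eqref{eq:mgf} give $\EE e^{H_i(c)}\le1$. The
functions $H_i$ with $i$ odd use disjoint sets of replicates, as do those
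with $i$ even. By the Cauchy--Schwarz inequality, for fixed
$b_p,\dots,b_L\in V$,
\[
  \EE\exp\Bigl\{\frac12\sum_{i=p}^LH_i(b_i)\Bigr\}
  \le\Bigl(\prod_{i\ge p\text{ odd}}\EE e^{H_i(b_i)}\Bigr)^{1/2}
     \Bigl(\prod_{i\ge p\text{ even}}\EE e^{H_i(b_i)}\Bigr)^{1/2}\le1.
\]
Now $H_p,\dots,H_L$ depend only on $Y^{j+1},\dots,Y^L$, which are
independent of $\cF_j$. By (R1) the bound holds conditionally on $\cF_j$
with $b_i=\beta c_i^\omega$. By Markov's inequality, a given script
violates the claim with probability at most $e^{-|\omega|-\lambda_1}$. Sum
over scripts using \eqref{eq:kraft}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $u_t^\circ$ be the analyst's choices in the $(L-1,\emptyset)$-run, in
which the last layer never moves. By (R1) they are independent of $Y^L$.
So by \eqref{eq:mgf} and Markov's inequality,
\begin{equation}\label{eq:last}
  |Y^L(u_t^\circ)-\theta(u_t^\circ)|
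  \le\frac{\lambda_t+\Lambda(\eta_tu_t^\circ)}{\eta_t}
  \quad\text{for all }t,
\end{equation}
except with probability at most $2\sum_te^{-\lambda_t}\le\alpha/4$. Let
$\cE$ be the event that \eqref{eq:last} holds and that the conclusion of
Lemma~\ref{lem:scripts} holds for $\beta=1$ and every $p$, and also for
$\beta=1/2$ and $p=1$. Then
\[
  \Pr(\cE^c)\le\alpha/4+2(L+1)e^{-\lambda_1}\le\alpha/2.
\]
Work on $\cE\cap\cP$ from now on.

Let $C_p$ be the total cost of the moves actually made by layers
$p,\dots,L$. It is finite because the number of moves is limited. Each
score starts at $0$ and each move raises it by at least $16$ times the
cost of the move. Hence the final states satisfy
\[
  \sum_{i=p}^LF_i(c_i)\ge16\,C_p.
\]
Apply Lemma~\ref{lem:scripts} with $\beta=1$ to the script of moves
actually made by the layers above $\max(p-2,0)$, and use (R2). For $p=1$
this script has cost $C_1$. With \eqref{eq:pilot} we get
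$16C_1-D\le2C_1+2\lambda_1$, that is,
\begin{equation}\label{eq:start}
  7C_1\le D/2+\lambda_1.
\end{equation}
For $p\ge2$ the script has cost $C_{p-1}$, so
$8C_p\le C_{p-1}+\lambda_1$. Either $C_p=0$ or $C_p\ge\lambda_1$, and in
both cases
\begin{equation}\label{eq:contract}
  C_p\le C_{p-1}/7.
\end{equation}
Therefore $C_L\le7^{-L}(D/2+\lambda_1)<\lambda_1$, which forces $C_L=0$.
\emph{The last layer never moves.} By (R2), $u_t=u_t^\circ$ for all $t$.

By \eqref{eq:start} and $\lambda_1>1$, the total number of moves is at
most $(D+1)/7$, which is less than $\lfloor D\rfloor+1$. So no layer
reaches its limit, and \eqref{eq:rest} holds for every layer in every
round. Summing \eqref{eq:rest} over $j$ gives
\[
  \Bigl|Y^L(u_t)-Y^0(u_t)-\sum_ja_j\Bigr|\le\sum_jh_j.
\]
Together with \eqref{eq:last}, this proves (i).

For (ii), let $c_1,\dots,c_L$ be the states at the end of a given round,
and let $\omega$ list all moves made through that round. In the
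$(0,\omega)$-run, $c_i^\omega=c_i$ for every $i$, and $|\omega|\le C_1$.
Lemma~\ref{lem:scripts} with $\beta=1/2$ and \eqref{eq:pilot} give
$\sum_iF_i(c_i/2)\le D+2C_1+2\lambda_1$. On the other hand, since
$F_i(c_i)\ge0$,
\[
  F_i(c_i/2)=\tfrac12F_i(c_i)+\Lambda(c_i)-2\Lambda(c_i/2)
  \ge\tfrac12\Lambda(c_i).
\]
Hence $\sum_i\Lambda(c_i)\le2D+4C_1+4\lambda_1$, which is at most
$3D+5\lambda_1$ by \eqref{eq:start}.
\end{proof}

\section{Normal and sub-Gaussian estimates}\label{sec:normal}

\subsection{An unknown rule, applied repeatedly}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $v=L+1$. Draw $G_0,\dots,G_L$ independently from $N(0,v\Sigma)$, with
average $\bar G$, and set $Y^j=Y+G_j-\bar G$. These vectors are jointly
normal and uncorrelated, so they are independent, each $N(\theta,v\Sigma)$.
Regard them as functionals on $V=\R^m$. Then \eqref{eq:mgf} holds with
$\Lambda(c)=v\,c^\top\Sigma c/2$.

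If $u_t^\top\Sigma u_t=0$, report the exact value $u_t^\top Y$ and pass
the zero vector to the layers. Otherwise rescale so that
$u_t^\top\Sigma u_t=1$. Take
\[
  \eta_t=4\sqrt{\lambda_t/v},\qquad D=d+2\log(2/\alpha).
\]
Then $h_j=(16\lambda_t+v\eta_t^2)/\eta_t=8\sqrt{v\lambda_t}$. The
half-length in \eqref{eq:interval} is $(8L+9/4)\sqrt{v\lambda_t}$, which
is within the stated bound. Since $\lambda_1\ge\max\{2,\log(2/\alpha)\}$,
\[
  1+D/(2\lambda_1)\le2+d/4<7^L.
\]
By Proposition~\ref{prop:cover}, it remains to show that
$\Pr(\cP)\ge1-\alpha/2$.

Write $\theta-Y^0=\sqrt v\,\Sigma^{1/2}\zeta$ with $\zeta$ standard normal
on the range of $\Sigma$. Let $\Pi$ project onto the span of the vectors
$\Sigma^{1/2}u_t$. The supremum of $\theta(c)-Y^0(c)-\Lambda(c)$ over the
span of the $u_t$ is $|\Pi\zeta|^2/2$. Condition on $\xi,Y^1,\dots,Y^L$.
Then $u_t$ depends on $\zeta$ only through
$\zeta^\top\Sigma^{1/2}u_s$, $s<t$. Orthonormalize the vectors
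$\Sigma^{1/2}u_t$ as they arrive. Each new direction is determined by the
coordinates of $\zeta$ along the earlier ones, so the new coordinate is
conditionally standard normal. There are at most $d$ directions, so
$|\Pi\zeta|^2$ is stochastically no larger than $\chi^2_d$. Thus
$\EE\exp(|\Pi\zeta|^2/4)\le2^{d/2}$, and
\begin{equation}\label{eq:chi}
  \Pr\{|\Pi\zeta|^2>2D\}\le2^{d/2}e^{-D/2}\le\alpha/2.
\end{equation}
This completes the proof.
\end{proof}

In this case the procedure is simple. Let $w_j=2v\Sigma c_j$ and
$\tau_t=8\sqrt{v\lambda_t}$. While $u_t^\top(Y^j-Y^{j-1}-w_j)$ is at least
$\tau_t$ in absolute value, add $\tau_t\Sigma u_t$ to $w_j$ with the same
sign. Then center the interval at $u_t^\top(Y^0+\sum_jw_j)$. Apart from
the moves, a round takes one multiplication by $\Sigma$ and $O(L)$ inner
products.

When the data are a sample, normality is unnecessary, and an upper bound
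on the noise can replace its exact covariance.

\begin{corollary}\label{cor:subg}
Let $X_1,\dots,X_n\in\R^m$ be independent, with
$\EE\exp\{c^\top(X_i-\theta)\}\le\exp(c^\top\Sigma c/2)$ for all $c$ and a
known $\Sigma$ of rank $d\ge1$. Let $L=\lceil\log_7(d+2)\rceil$ and
$b=\lfloor n/(L+1)\rfloor\ge1$. There is a procedure with half-lengths at
most $8(L+1)(\lambda_t\,u_t^\top\Sigma u_t/b)^{1/2}$ that has
$\SoS\le\alpha$ over infinitely many rounds, for every analyst.
\end{corollary}

\begin{proof}
Let $Y^0,\dots,Y^L$ be the means of disjoint groups of $b$ observations,
and repeat the preceding proof with $v=1/b$. Only the bound on the pilot
changes. The vector $\zeta$ lies in the range of $\Sigma$ and satisfies
$\EE e^{c^\top\zeta}\le e^{|c|^2/2}$. With $g$ an independent standard
normal vector on that range,
$\EE e^{|\zeta|^2/4}=\EE e^{g^\top\zeta/\sqrt2}\le\EE e^{|g|^2/4}=2^{d/2}$.
So \eqref{eq:chi} still holds.
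\end{proof}

\subsection{Any rule that selects $k$ of $m$}

Now let $S$ be a selection rule in the sense of \citet{bhs}: a measurable
map from a vector of $m$ estimates to a set of indices, here at most $k$
of them, with $k$ finite. Splitting selects with one vector of estimates
and reports another, and applying $S$ to the reported vector brings the
selection bias back. Theorem~\ref{thm:main} gives a single vector that can
be used for both purposes. Write $\sigma_i^2=\Sigma_{ii}$ and
$\|x\|^2=x^\top\Sigma^+x$, where $\Sigma^+$ is the pseudoinverse.

\begin{corollary}\label{cor:rule}
Let $d=\rank\Sigma$, $L=\lceil\log_7(d+2)\rceil$, $0<\gamma\le1/2$, and
\[
  r=8(L+1)^{3/2}\sqrt{\gamma^{-1}\log(32Lk^2d^2/\alpha)}.
\]
There is a randomized estimator $\hat\theta$, computed with at most $d$
evaluations of $S$, such that for every $\theta$, with probability at
least $1-\alpha$,
\[
  |\hat\theta_i-\theta_i|\le3r\sigma_i\ \text{ for all } i\in S(\hat\theta),
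  \qquad\text{and}\qquad
  \|\hat\theta-\theta\|\le\|Y'-\theta\|,
\]
where $Y'$ is defined in \eqref{eq:fission}.
\end{corollary}

For example, the coefficients of all submodels of a normal linear
regression with $p$ predictors and known variance have $k,d\le p$. For
every model selection procedure the multiplier $3r$ is $O(\log^2p)$ at
fixed $\alpha$ and $\gamma$. The simultaneous multiplier of \citet{berk}
can be of order $\sqrt p$. The price is that the model is selected from
$\hat\theta$ in place of $Y$.

\begin{proof}
Start from $\hat\theta=Y'$. Run Theorem~\ref{thm:main} on $Y''$ with $kd$
rounds and level $\alpha/2$, so an interval for $\theta_i$ has half-length
at most $r\sigma_i$. In each \emph{pass}, request intervals for all
$i\in S(\hat\theta)$. If every center is within $2r\sigma_i$ of
$\hat\theta_i$, stop. Otherwise take the first $i$ for which this fails,
let $s$ be the sign of the center minus $\hat\theta_i$, and add
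$sr\Sigma e_i/\sigma_i$ to $\hat\theta$, where $e_i$ is the $i$th
coordinate vector. Make at most $d$ passes.

By Theorem~\ref{thm:main} and the bound in \eqref{eq:chi}, with
probability at least $1-\alpha$ all the intervals cover and
$\|Y'-\theta\|^2\le4d+8\log(2/\alpha)<dr^2$. On this event each correction
has $s(\theta_i-\hat\theta_i)>r\sigma_i$. It changes
$\|\hat\theta-\theta\|^2$ by
$r^2-2rs(\theta_i-\hat\theta_i)/\sigma_i<-r^2$. So there are fewer than
$d$ corrections, and some pass stops. At that pass
$|\hat\theta_i-\theta_i|\le3r\sigma_i$ for all $i\in S(\hat\theta)$.
\end{proof}

\section{Bounded responses with a known covariate distribution}
\label{sec:np}

Let $(W_i,R_i)$, $1\le i\le n$, be IID, with $W_i$ in an arbitrary
measurable space and $|R_i|\le1$. In round $t$ the analyst names a
function $f_t$ with $|f_t|\le1$, and the parameter is
\[
  \theta(f_t)=\EE\{f_t(W)R\},
\]
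the expectation being over a new observation. Assume that the law of $W$
is bounded above by a known measure $Q$ of finite total mass $B$. If the
law of $W$ is known, $B=1$. This is the case when units are drawn with
replacement from a frame whose covariates are recorded. Nothing is assumed
about the law of $R$ given $W$.

\begin{theorem}\label{thm:np}
Let $L=\lceil\log_7(n+2)\rceil$. There is an explicit procedure whose
$t$th interval has half-length
\[
  40\,L^{3/2}\sqrt{B\lambda_t/n},
\]
and which has $\SoS\le\alpha$ over infinitely many rounds, for every such
distribution and every analyst.
\end{theorem}

\noindent The proof is in Appendix~\ref{app:np}.

If $R$ is a label in $\{-1,1\}$ and $f$ is a classifier, then
$\{1+\theta(f)\}/2$ is its accuracy. One test set can therefore score
polynomially many adaptively designed classifiers, all to within
$O(\log^2n/\sqrt n)$. In a balanced randomized experiment, let $R$ be the
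outcome signed by treatment arm and $f$ the indicator of a subgroup. Then
$2\theta(f)$ is the population gain from treating that subgroup. Taking
$R=1$ and including a label with $B$ possible values in $W$ covers all
bounded losses for multiclass prediction.

\section{Comparisons}\label{sec:compare}

Table~\ref{tab:compare} lists the orders of the half-lengths for normal
estimates. The Bonferroni order is a lower bound for intervals of fixed
length. Indeed, for $k$ prespecified independent coordinates and a
diffuse normal prior, the posterior coverage of any box is at most that of
the box centered at the posterior mean. So Theorem~\ref{thm:main} is
optimal up to the factor $\log^{3/2}k$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|c|}
\hline
Method & Selection allowed & Half-length\\
\hline\hline
Bonferroni & none & $\sqrt{\log k}$\\
One split & one stage & $\sqrt{\log k}$\\
Scheff\'e & arbitrary & $\sqrt{\rank\Sigma}$\\
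A fresh split in each round & adaptive & $\sqrt{k\log k}$\\
Added noise & adaptive & $k^{1/4}$, up to logarithms\\
Theorem~\ref{thm:main} & adaptive & $\log^2k$\\
\hline
\end{tabular}
\caption{Order of the half-length, in standard errors, for $k$ selected
linear combinations and fixed $\alpha$.}
\label{tab:compare}
\end{table}

The intervals of Bonferroni, Scheff\'e, \citet{bhs}, \citet{berk} and
\citet{shi} all contain the usual estimate $u_t^\top Y$. No intervals with
that property can match Theorem~\ref{thm:main}. The argument is a version
of the correlation attack used by \citet{dwork15a} and \citet{wang}.

\begin{prop}\label{prop:centered}
Let $\Sigma=I_m$, $m\ge27$ and $k=m+1$. Suppose a procedure has
$\SoS\le1/2$ for every $\theta$ and every analyst, and that for unit
vectors $u_t$ its intervals contain $u_t^\top Y$ and have length at most
$\ell$. Then $\ell\ge m^{1/4}$.
\end{prop}

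\begin{proof}
Suppose $\ell<m^{1/4}$. The analyst requests the $m$ coordinates and
obtains a vector $a$ of midpoints. She then requests
$u=(a-\theta)/|a-\theta|$, or any unit vector if $a=\theta$. Put
$Z=Y-\theta$ and $e=a-Y$. Then $|e|^2\le m\ell^2/4$, and $e$ depends only
on $Y$ and the procedure's random numbers.

Draw $\theta\sim N(0,\tau^2I)$. As $\tau\to\infty$, the total variation
distance between the law of $(Y,Z)$ and the product of its marginals tends
to $0$. Under the product law, $(a-\theta)^\top Z=|Z|^2+e^\top Z$ has mean
$m$ and variance at most $2m+m\ell^2/4$. By Chebyshev's inequality it is
below $m/2$ with probability at most $(8+\ell^2)/m<1/2$. So for large
$\tau$ there is positive probability that $(a-\theta)^\top Z\ge m/2$ and
all intervals cover. Then $|a-\theta|\le\ell\sqrt m/2$, so
$u^\top Z\ge\sqrt m/\ell>\ell$. But the last interval contains both
$u^\top Y$ and $u^\top\theta$, a contradiction.
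\end{proof}

Nor can the analyst be shown $Y$ itself if her rule is unknown, even when
she selects just one parameter.

\begin{prop}\label{prop:raw}
Let $\Sigma=I_m$. Suppose an interval of half-length $r$, computed from
$Y$ and a unit vector $u$, covers $u^\top\theta$ with probability at least
$3/4$ for every $\theta$ and every rule $u=u(Y)$. Then $2r^2$ is at least
the median of $\chi^2_m$.
\end{prop}

\begin{proof}
Draw $\theta\sim N(0,I)$ and an independent uniform sign $s$. The vector
$T=\theta-Y/2$ is $N(0,I/2)$ and independent of $Y$. Let $u=sT/|T|$, which
for fixed $(\theta,s)$ is a function of $Y$. Then
$u^\top\theta=u^\top Y/2+s|T|$, and $s$ is independent of $(Y,u,|T|)$. If
$|T|>r$, the interval covers for at most one value of $s$. Hence
$\Pr\{|T|>r\}\le1/2$.
\end{proof}

For Theorem~\ref{thm:np}, the closest results are those on reusing a test
set. Private multiplicative weights handles exponentially many adaptive
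choices on a finite sample space, with error of order $n^{-1/3}$ times
logarithmic factors, one of which involves the size of the space
\citep{bassily}. The leaderboards of \citet{bh} and \citet{hardt} have
errors of order $n^{-1/3}$ and $n^{-2/5}$ up to logarithms, and track only
the best score so far. Those methods do not need $Q$. Given $Q$,
Theorem~\ref{thm:np} attains the exponent $1/2$ for every score, on any
sample space. Some such knowledge is necessary: without it, on a large
enough space, no procedure stays accurate beyond order $n^2$ rounds
\citep{su}.

\section{Discussion}

\citet{bhs} shortened intervals by using knowledge of the selection rule.
The results here use knowledge of the noise. When its covariance, or a
suitable bound on its moment generating function, is known, an error
discovered in one direction can be corrected in all related directions at
once. Selection of any complexity, repeated any number of times, then
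costs a logarithmic power more than listing the parameters in advance.

There are three limitations. First, these are results about rates, and the
constants are large. For $k=d=10^6$ and $\alpha=0.05$, the bound in
Theorem~\ref{thm:main} is about $1300$ standard errors, which is still
longer than Scheff\'e's. For the $k$ largest of a moderate number of
independent estimates, the intervals of \citet{bhs} remain much shorter.
Second, I do not know whether the factor $\log^{3/2}d$ can be removed. A
factor $\sqrt L$ comes from splitting the data, and a factor $L$ from
adding the tolerances of the layers. Third, the question of \citet{elder}
for completely general distributions is not settled here, because the
procedure needs the function $\Lambda$.

\appendix
\section{Proof of Theorem~\ref{thm:np}}\label{app:np}

Let $V$ be the space of bounded measurable functions of $W$. Since
$n\ge L$, the integer $b=\lfloor n/L\rfloor$ satisfies $b\ge n/(2L)$. For
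$1\le j\le L$, let $Y^j(c)$ be the average of $c(W_i)R_i$ over the $j$th
of $L$ disjoint groups of $b$ observations. Set
\[
  Y^0=0,\qquad
  \Lambda(c)=2b\int\{\cosh(c/b)-1\}\,dQ,\qquad
  D=b/4,\qquad
  \eta_t=\sqrt{b\lambda_t/B}.
\]
Note that $B\ge1$. If $\lambda_t>b$, the claimed half-length exceeds $1$,
and the interval centered at $0$ covers. So run the procedure of
Section~\ref{sec:general} only for the rounds with $\lambda_t\le b$, and
report its centers with the claimed half-length.

\medskip\noindent\emph{The hypotheses of Proposition~\ref{prop:cover}.}
For a bounded random variable $X$,
\[
  \log\EE e^{X-\EE X}\le\EE(e^X-1-X)\le2\,\EE(\cosh X-1).
\]
Apply this to $X=c(W)R/b$ and use $|R|\le1$ and the bound $Q$ on the law
of $W$. Summing over the $b$ observations gives \eqref{eq:mgf}. Next,
$2(\cosh x-1)\ge x^2$ implies
\[
  \theta(c)\le\EE|c(W)|\le\EE\{c(W)^2\}/b+b/4\le\Lambda(c)+D,
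\]
so $\cP$ always holds. Also $7^L\ge n+2>1+D/(2\lambda_1)$, and the power
series of $\cosh$ shows that $\Lambda(c/2)\le\Lambda(c)/4$. Hence on $\cE$
the intervals \eqref{eq:interval} all cover, and in every round
\[
  \sum_j\Lambda(c_j)\le3b/4+5\lambda_1\le6b.
\]

\medskip\noindent\emph{The lengths.}
Since $\eta_t\le b$, we have
$\kappa\equiv\cosh(\eta_t/b)-1\le0.55\,\lambda_t/(bB)$. The addition
formula for $\cosh$ gives
\[
  \Lambda_j^++\Lambda_j^--2\Lambda(c_j)
  =4b\int\cosh(c_j/b)\{\cosh(\eta_tf_t/b)-1\}\,dQ
  \le\{4bB+2\Lambda(c_j)\}\kappa.
\]
On $\cE$ these terms sum to at most $(2.2L+6.6)\lambda_t$. Also
$\Lambda(\eta_tf_t)\le2bB\kappa\le1.1\lambda_t$. The half-length in
\eqref{eq:interval} is therefore at most
\[
  (18.2L+8.7)\,\lambda_t/\eta_t
  \le27L\sqrt{B\lambda_t/b}
  \le40L^{3/2}\sqrt{B\lambda_t/n}.
\]
So on $\cE$ each reported interval contains the interval
\eqref{eq:interval}, and covers its parameter. \qed

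\end{document}
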